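# Modularity of fibres in rigid local systems over CM fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F$ be a totally real or CM number field, with Galois closure $\tilde F$ over $\mathbb Q$. Let $\ell$ be any prime, possibly $2$, and let $\epsilon$ be the $\ell$-adic cyclotomic character. A semisimple representation $\rho:G_F\to\mathbf{GL}_2(\bar{\mathbb Q}_\ell)$ has *weight two* if it is unramified almost everywhere and de Rham above $\ell$, with Hodge–Tate weights $\{0,1\}$ at every embedding. (Here $\epsilon^{-1}$ has weight $1$.) It is *modular* if it is attached to a cuspidal automorphic representation of $\mathbf{GL}_2(\mathbb A_F)$ which is cohomological for trivial coefficients, or to a sum of two Hecke characters.

A representation $\varrho:G_{F(t)}\to\mathbf{GL}_2(\bar{\mathbb Q}_\ell)$ is *rigid* if it is geometrically irreducible and unramified outside $t=0,1,\infty$. Write $\sigma_0,\sigma_1,\sigma_\infty$ for its monodromy matrices, and $\varrho[x]$ for its fibre at $x\in F-\{0,1\}$.

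Suppose that one $\sigma_j$ is unipotent, and let $n$ be the least common multiple of the orders of the eigenvalues of the $\sigma_j$. Darmon [Da] showed that $\varrho[x]$ is modular over $\mathbb Q(\zeta_n)^+$ under three assumptions: that $x\in\mathbb Q$, that $8\nmid n$, and that modularity lifting holds with no hypothesis on the residual image. Mocanu, Pacetti and Villagra Torcomian [MPV] recently removed the last assumption in many cases. They keep a $2$-adic condition on the monodromy and exclude some values of $x$. They also point out that work of Le Hung on elliptic curves extends their method to totally real $x$. Other cases are treated in [H1] and [H2]. Over imaginary CM fields, the results that I know concern the few families whose fibres are elliptic curves ([AKT], [CN], [OA], and Le Hung's work).

We remove all three assumptions, and allow any CM field.

THEOREM 1.1. *Let $F$ be totally real or CM. Let $\varrho$ be a rigid representation of $G_{F(t)}$ for which one of the $\sigma_j$ is unipotent up to a scalar. Twist $\varrho$ by a character of $G_F$ so that $\epsilon\det\varrho$ has finite order. Then $\varrho[x]$ has weight two and is modular, for every $x\in F-\{0,1\}$.*

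Such a twist exists, since every $\ell$-adic character is a square up to a character of finite order. For totally real $F$ one obtains Hilbert modular forms of parallel weight two. The representations with finite coefficients in [Da] are reductions of $\ell$-adic ones [Da, Prop. 3.4], so they are covered too.

The proof rests on a lifting theorem. Let $F$ be a CM field containing $\zeta_{2\ell}$. Call $\bar\rho:G_F\to\mathbf{GL}_2(\bar{\mathbb F}_\ell)$ *tractable* if:

(a) it is irreducible, and its image either has order prime to $\ell$ or contains a conjugate of $\mathbf{SL}_2(\mathbb F_q)$, for a power $q\ne2,3,5$ of $\ell$;

(b) there is $g\in G_{\tilde F}$ such that $\bar\rho(\sigma g\sigma^{-1})$ has distinct eigenvalues for all $\sigma\in G_{\mathbb Q}$.

By Chebotarev's theorem, (b) says that $\bar\rho$ is decomposed generic in the sense of [ACC+].

THEOREM 1.2. *Let $\rho_0$ and $\rho$ have weight two and the same tractable reduction. If $\rho_0$ is modular, then so is $\rho$.*

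The closest earlier result is [CN, Theorem 5.2]. There $\ell$ is odd, and at each place above $\ell$ the two representations must be of the same kind: ordinary, non-ordinary, or not potentially crystalline. Congruences between rigid representations do not respect this distinction, and the prime $2$ is needed when $8\mid n$.

Theorem 1.2 is proved in Sections 3 and 4. In Section 5 we show that, for fixed $x$, the modularity of one fibre without CM implies that of all. Section 6 then moves $x$ until a fibre becomes congruent to an induced representation. No previously known modularity theorem for elliptic curves is used.

## 2. Rigid representations

Say that a representation of weight two *has CM* if it becomes reducible over a finite extension. It is then a sum of algebraic Hecke characters or is induced from one, so it is modular. Modularity is unaffected by twists of finite order, and by solvable extensions of totally real or CM fields [ACC+, Prop. 6.5.13]. We use these facts freely. In particular we may adjoin roots of unity to $F$.

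Put $\mathbf e(a)=e^{2\pi ia}$. Let $\alpha=(\alpha_0,\alpha_1,\alpha_t,\alpha_\infty)$ be nonzero elements of $\frac1N\mathbb Z/\mathbb Z$ with sum zero. Let $V_\alpha$ be the $H^1_c$ of $\mathbb P^1-\{0,1,t,\infty\}$ with coefficients in the Kummer sheaf of
$$z^{\alpha_0}(z-1)^{\alpha_1}(z-t)^{\alpha_t}.$$
It is a rigid representation over $\mathbb Q(\zeta_N)(t)$, with the following standard properties ([DM], [Ka]).

* The fibres $V_\alpha[x]$ are eigenspaces in the $H^1$ of a curve, and form compatible systems. They have weight two if the fractional parts of the four $u\alpha_j$ have sum $2$ for every $u\in(\mathbb Z/N)^\times$.
* The eigenvalues of $\sigma_j$ have ratio $\mathbf e(\alpha_j+\alpha_t)^{\pm1}$.
* If the prime-to-$\ell$ parts of the $\alpha_j$ are all nonzero, the reduction $\bar V_\alpha$ depends only on them and is geometrically irreducible.

For nonzero $a,b\in\mathbb Q/\mathbb Z$, put $V_{a,b}=V_{(a,b,-b,-a)}$. Its fibres have weight two. Its monodromy has eigenvalues
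$$\{1,\mathbf e(a-b)\},\qquad\{1,1\},\qquad\{\mathbf e(b),\mathbf e(-a)\}\tag{1}$$
at $0,1,\infty$. The fibre $V_{1/2,1/2}[x]$ comes from the Legendre curve $E_x:y^2=z(z-1)(z-x)$.

LEMMA 2.1. *Let $\varrho$ be as in Theorem 1.1, with $\sigma_1$ unipotent up to a scalar. Over a cyclotomic extension of $F$, it is the twist of some $V_{a,b}$ by a character of finite order unramified outside $0,1,\infty$. If $2a\ne0$, the pullback of $V_{a,a+1/2}$ by $\phi(t)=(2t-1)^2$ is such a twist of $V_{2a,2a}$.*

*Proof.* The eigenvalues of the $\sigma_j$ are roots of unity [Da, Lemma 2.2]. After a Kummer twist they take the form (1), and irreducibility means that $a,b\neq0$. An irreducible triple in $\mathbf{GL}_2$ with product $1$ is determined by its eigenvalues. So Schur's lemma gives the twist, and determinants show that it has finite order. The last assertion follows from (1). □

LEMMA 2.2. *Let $N$ be the common denominator of $a,b$. The projectivization of $V_{a,b}$ extends uniquely to $\mathbb Q(\zeta_N)^+(t)$. So does that of $\bar V_{a,b}$, if $a,b$ have nonzero prime-to-$\ell$ parts. If $a=b$, the compatible system $V_{a,a}$ itself extends.*

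*Proof.* Complex conjugation on $\zeta_N$ takes $V_{a,b}$ to $V_{-a,-b}$. The substitution $z\mapsto t/z$ identifies this with a twist of $V_{a,b}$. The geometric monodromy is irreducible and contains a nontrivial unipotent, so its centralizer in $\mathbf{PGL}_2$ is trivial. This gives existence and uniqueness. For $a=b$, use the quotient of $y^N=z(z-1)/(z-t)$ by $(z,y)\mapsto(t/z,1/y)$. □

## 3. Local deformation rings

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, with uniformizer $\varpi$. We take it large enough that all components below are geometrically irreducible.

Let $K$ be a finite extension of some $\mathbb Q_p$ containing $\zeta_{2\ell}$. Put $d_K=[K:\mathbb Q_\ell]$ if $p=\ell$, and $d_K=0$ otherwise. Let $X$ be the spectrum of the lifting ring of the trivial two-dimensional mod $\varpi$ representation of $G_K$. For a reduced $\mathcal O$-flat closed subscheme $Y$, write $\bar Y$ for its special fibre and $[\bar Y]$ for the associated cycle.

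Given $\psi_1,\psi_2:G_K\to1+\varpi\mathcal O$, let $X(\psi_1,\psi_2)$ be the closed set of lifts which are extensions of an unramified twist of $\psi_2$ by an unramified twist of $\psi_1$.

LEMMA 3.1. *The set $X(1,\epsilon^{-1})$ has two components $X^u$ and $X^s$, of dimension $5+d_K$. Their special fibres are irreducible and distinct. If $\psi_1\psi_2^{-1}\epsilon^{-1}$ is ramified, then $X(\psi_1,\psi_2)$ is irreducible of the same dimension, and its special fibre has support $\bar X^u\cup\bar X^s$.*

*Proof.* Let $\tilde X\subset\mathbb P^1_X$ classify a lift with a line of the required kind. Its closed fibre is $\mathbb P^1$. The maximal pro-$\ell$ quotient of $G_K$ has $d_K+2$ generators and one relation. So the completed local rings of $\tilde X$ have the form
$$\mathcal O[[a,y,z,b_1,\dots,b_{d_K+2}]]\big/\Big(\sum c_ib_i\Big),\qquad c_i\in\mathcal O[[a,y]].$$
Here $a,y$ describe the unramified twists, $z$ the line, and the $b_i$ the cocycle. By Tate duality, the $c_i$ cut out the locus where the diagonal characters have ratio $\epsilon$. In suitable coordinates the equation is therefore $yb_1+\beta b_2=0$, with $\beta\in\varpi\mathcal O$. We have $\beta=0$ in the first case and $\beta\neq0$ in the second.

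If $\beta\ne0$, these rings are domains, so $\tilde X$ is irreducible. If $\beta=0$, there are two regular connected components, $b_1=0$ and $y=0$. Their images are $X^u$ and $X^s$.

The special fibre of $\tilde X$ does not depend on the $\psi_i$, and likewise has two components. On each, the map to $X$ is generically finite, since the generic lift is not scalar. Their images differ, since the diagonal characters agree identically on only one. □

If $p\ne\ell$, then $X^u\cup X^s$ is the locus where inertia is unipotent.

From now on let $p=\ell$, with ramification index $e$ and residue degree $f$. Assume that $2(\ell-1)\mid e$, and that $G_K$ fixes the $\ell$-torsion of some elliptic curve over $\mathbb Q_\ell$ with good supersingular reduction. For an inertial type $\tau$, let $X_\tau$ be the closure of the potentially crystalline lifts of weights $\{0,1\}$ and type $\tau$. It is empty or equidimensional of dimension $5+d_K$, with regular generic fibre. The potentially semistable loci have the same dimension [Ki2]. Note that $X^u$ is a component of $X_1$, and that the semistable locus is $X_1\cup X^s$.

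The next lemma extends to tame types the connectedness results of Kisin [Ki1], Gee and Imai. The use of the tree follows Hellmann's treatment of Kisin varieties.

LEMMA 3.2. *If $\tau\ne1$ is tame, then $X_\tau$ is empty or irreducible. The scheme $X_1$ has exactly one component $X^n$ besides $X^u$. The cycles $[\bar X^u],[\bar X^s],[\bar X^n]$ are linearly independent.*

*Proof.* Let $K'/K$ be a tame Galois extension trivializing $\tau$, and let $K_\infty$ be generated by compatible $\ell$-power roots of a uniformizer. Breuil–Kisin modules of height one over $K'$ classify finite flat group schemes, and restriction of finite flat representations to $K'K_\infty$ is fully faithful. For $\ell=2$ both facts are in [Kim]. By full faithfulness, the actions of $G_{K'}$ and $G_{K_\infty}$ attached to a module with descent data combine to an action of $G_K$.

These are the only points at which the construction of [Ki1], [CL], [CEGS] depends on the parity of $\ell$. It gives a projective scheme over $X$ with generic fibre $X_\tau[1/\ell]$. Up to formally smooth factors, this scheme is locally a local model for $\mathrm{Res}_{K/\mathbb Q_\ell}\mathbf{GL}_2$ at Iwahori or maximal level. Its flat closure has the same points and has reduced special fibre ([Gö], [PR]). As in [Ki1, §2.4], the components of $X_\tau$ therefore correspond to the connected components of the closed fibre $\mathcal K$.

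We describe $\mathcal K(\bar{\mathbb F}_\ell)$. Identify the standard apartment in the tree of $\mathbf{SL}_2(\bar{\mathbb F}_\ell((u)))$ with $\mathbb R$, with vertices $\mathbb Z$. The substitution $u\mapsto u^\ell$ induces a map $\varphi$ of the tree. It multiplies distances by $\ell$, and is $s\mapsto\ell s$ on $\mathbb R$.

If $X_\tau\neq\emptyset$, then $\tau=\xi\oplus\xi^{-1}$. Let $\theta\in\mathbb Z_{(\ell)}/\mathbb Z$ be the exponent of the tame character $\xi$, and put $\Theta_i=\pm2\ell^i\theta+2\mathbb Z$ for $i\in\mathbb Z/f$. A lattice with descent data in the trivial étale $\varphi$-module is an $f$-tuple of norms on $\bar{\mathbb F}_\ell((u))^2$. The determinant condition gives each norm the volume $e/(\ell-1)$, an even integer. Thus $\mathcal K$ consists of the tuples $(P_i)$, with $P_i$ in the $\mathbf{SL}_2$-orbit of $\Theta_i$, such that
$$\operatorname{dist}(\varphi P_{i-1},P_i)\le e\quad\text{for all }i.\tag{2}$$

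The group $\mathbf{GL}_2(\bar{\mathbb F}_\ell)$ acts on $\mathcal K$. By Borel's theorem, every connected component contains a point fixed by a Borel subgroup. Such a point is a tuple of numbers $s_i\in\Theta_i$ with $s_i\ge0$. Put $M=\max s_i$; by (2), $M\le e/(\ell-1)$.

Suppose that $M>1$ and that the $s_i$ are not all equal to $e/(\ell-1)$. Then some $i$ has $s_i=M$ and $\ell s_{i-1}-e<M$. Otherwise $s_i=M$ would give $\ell s_{i-1}=e+M\ge\ell M$, hence $s_{i-1}=M=e/(\ell-1)$, and so on around the cycle.

Let $m\geq1$ be the largest integer less than $M$. Then $M'=2m-M\ge0$ is the predecessor of $M$ in $\Theta_i$. Since $\ell s_{i-1}-e\in\Theta_i$, we have
$$\ell s_{i-1}-e\le M',\qquad s_{i+1}\le m+1\le\ell m.$$
By the triangle inequality through $m$ and $\ell m$, condition (2) still holds if $P_i$ is replaced by any point at distance $M-m$ from $m$. (When $f=1$, the new distance is at most $\ell M-M'\le e$.) These points form a projective line joining $M$ to $M'$.

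Repeating this move, we reach the unique tuple with all $s_i\in[0,1]$. The only exception is the constant tuple $e/(\ell-1)$, which occurs only for $\tau=1$. So $X_\tau$ has at most one component for $\tau\ne1$, and $X_1$ has at most two.

It remains to find a point of $\bar X_1$ outside $\bar X^u\cup\bar X^s$. Let $\bar r$ be the mod $\ell$ representation of $G_{\mathbb Q_\ell}$ given by the supersingular curve. Its crystalline deformation ring with weights $\{0,1\}$ and determinant $\epsilon^{-1}$ is flat of relative dimension one. Let $r$ be the representation over a one-dimensional domain quotient $B$ of its special fibre. Then $r|_{G_K}$ is a point of $\bar X_1$.

Suppose that $r|_{G_K}$ were an extension of unramified characters. Since $r$ is absolutely irreducible, Clifford's theorem would make the image of inertia finite. A power of Frobenius would then be scalar, and $r$ would have finite image. This is impossible, because $B$ is generated by traces. □

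LEMMA 3.3. *If $m_u[\bar X^u]+m_n[\bar X^n]$ is a linear combination of cycles $[\bar X_\tau]$ with $\tau$ tame, then $m_u=m_n$.*

*Proof.* By [EG, §§4.8, 8.3], $\bar X_\tau$ is versal for a closed substack $\mathcal X_\tau$ of the Emerton–Gee stack, of finite type and equidimensional of dimension $d_K$. Hence $[\bar X_\tau]$ is a linear combination of the pullbacks $Z_{\mathcal T}$ of the irreducible components $\mathcal T$ of $\mathcal X_\tau$. For distinct $\mathcal T$, the cycles $Z_{\mathcal T}$ have no common component.

It is enough to show that $\mathcal X_1$ is irreducible. Indeed, any combination of the $Z_{\mathcal T}$ supported on $\bar X_1$ is then a multiple of $[\bar X_1]=[\bar X^u]+[\bar X^n]$, and Lemma 3.2 applies. For odd $\ell$ the irreducibility is due to Caraiani, Emerton, Gee and Savitt. The following argument works for all $\ell$.

Let $\mathcal C$ be the reduced stack of rank two Breuil–Kisin modules in characteristic $\ell$ whose $f$ partial Frobenius maps have determinants of valuation $e$. It is irreducible of dimension $ef=d_K$, its local model being a product of $f$ Schubert varieties of dimension $e$. Let $\mathcal Y$ be the fibre product of $\mathcal X_1$ and $\mathcal C$ over the stack of étale $\varphi$-modules.

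The map $\mathcal Y\to\mathcal X_1$ is projective and surjective. So each component of $\mathcal X_1$ is dominated by a component of $\mathcal Y$ of dimension at least $d_K$. The map $\mathcal Y\to\mathcal C$ is fully faithful on $\bar{\mathbb F}_\ell$-points, by the full faithfulness quoted above. So $\mathcal Y$ has at most one such component. □

## 4. The lifting theorem

We prove Theorem 1.2 by the patching method of [CG] and [ACC+, §6]. The new step is to apply Taylor's comparison of congruent types [Ta] at the places above $\ell$.

*Reductions.* Let $\pi_0$ correspond to $\rho_0$. As in [ACC+, §6.5], we compose $F$ with a solvable CM extension of $\mathbb Q$, linearly disjoint from the Galois closure of the field cut out by $\bar\rho$. This preserves tractability. We may then assume that there is a finite set $S=S_\ell\sqcup\Sigma$ of places, stable under complex conjugation, with these properties.

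* Both $\rho$ and $\pi_0$ are unramified outside $S$, and $\Sigma$ contains places of two residue characteristics.
* At each $v\in S$, $\bar\rho$ is trivial, $\rho$ is semistable, and $\pi_0$ has an Iwahori-fixed vector. For $v\mid\ell$, $F_v$ is as in Section 3.
* Every prime below $S$ or ramified in $F$ splits in an imaginary quadratic subfield of $F$.
* Every $\ell$-adic place of $F^+$ has local degree at most $d/4$, where $d=[F^+:\mathbb Q]$.

Let $\mu$ be the group of $\ell$-power roots of unity in $F$, and put $F_N=F(\zeta_{\ell^N|\mu|})$. This is a cyclic extension of $F$.

*Taylor–Wiles primes.* The treatment of $\zeta_\ell\in F$ follows Thorne [Th]. Let $H$ be the image of $\bar\rho$, and let $\mathrm{ad}$ be the full adjoint representation. By (a), $H$ has no quotient of order $\ell$, its semisimple elements span $\mathrm{ad}$, and $H^1(H,\mathrm{ad})=0$ (see [GHT, Cor. 9.4]).

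Take a class in $H^1(G_{F,S},\mathrm{ad})$ which is not in the line inflated from $\mathrm{Gal}(F_N/F)$. It remains nonzero on $G_{F_N}\cap\ker\bar\rho$. For some $h\in H$ with distinct eigenvalues, its values on this group do not all lie in $(h-1)\mathrm{ad}$. By Chebotarev's theorem, the class is nonzero at a place of degree one which splits in $F_N$ and has Frobenius $h$.

So, for a fixed large $r$, there are sets $Q_N$ of $r$ such places whose dual Selmer group has dimension at most $1$. Let $R_N$ be the ring of deformations unramified outside $S\cup Q_N$, framed at $S$. Since $h^0(\mathrm{ad}(1))=1$, Wiles's formula shows that $R_N$ is a quotient of
$$R_\infty=\Big(\widehat\bigotimes_{v\in S}R_v^\square\Big)[[x_1,\dots,x_{2r-4d}]].$$

*Cohomology.* Let $\mathrm{Iw}_v$ be the Iwahori subgroup and $\mathrm{Iw}_{v,1}$ its pro-unipotent radical. A *coefficient system* $\sigma=(\sigma_v)_{v\in S}$ consists of a lattice in a smooth representation of $\mathbf{GL}_2(\mathcal O_{F_v})$ for each $v\mid\ell$, and a character of $\mathrm{Iw}_v/\mathrm{Iw}_{v,1}$ for each $v\in\Sigma$. All are required to be trivial on $\mu$. We use only finitely many, and above $\ell$ these are successive extensions of lattices in types.

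Let $Y$ be the locally symmetric space for $\mathbf{GL}_2/F$ of the following neat level. At $v\in\Sigma$ it is $\mathrm{Iw}_{v,1}$. At $v\in Q_N$ it is the kernel of $\mathrm{Iw}_v\to(\mathbb Z/\ell^N)^2$. Elsewhere it is maximal. Put
$$D=\Big(\prod_{v\in\Sigma}\mathrm{Iw}_v/\mathrm{Iw}_{v,1}\Big)\Big/\mu,\qquad\Delta_N=(\mathbb Z/\ell^N)^{2r},\qquad \sigma_\ell=\bigotimes_{v\mid \ell}\sigma_v .$$
Then $D\times\Delta_N$ acts on $(Y,\sigma_\ell)$, though not freely. Let $\mathfrak m$ be the Hecke ideal of $\bar\rho$. The next lemma is a variant of a result of [AKT] for $\mathbf{PGL}_2$.

LEMMA 4.1. *The complex $R\Gamma(Y,\sigma_\ell)_{\mathfrak m}$ is perfect over $\mathcal O[D\times\Delta_N]$.*

*Proof.* Let $P$ be the Sylow $\ell$-subgroup. We must show that $H^i_P(Y,\sigma_\ell/\varpi)_{\mathfrak m}=0$ for $i>\dim Y$. In these degrees, $Y$ and its Hecke correspondences may be replaced by the loci where $P$ has nontrivial stabilizer.

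Each stabilizer is a finite abelian subgroup of $\mathbf{GL}_2(F)$ modulo its scalars, so it is cyclic. Hence this locus in $Y$ is a finite disjoint union of pieces, each fixed by a noncentral $\gamma\in\mathbf{GL}_2(F)$ of $\ell$-power order. The algebra $F[\gamma]$ is $F\times F$ or a subfield of $F(\zeta_{\ell^\infty})$. Its idele class group acts on the piece by left translation, and acts on the equivariant cohomology through a finite quotient.

Let $w$ be a place outside $S\cup Q_N$ which splits in $F[\gamma]$. Exactly two neighbours at $w$ of a $\gamma$-stable lattice are $\gamma$-stable. They are its translates by the two uniformizers above $w$. So $T_w=2$ on $H^i_P$ whenever $w$ splits completely in a certain abelian extension of some $F(\zeta_{\ell^m})$.

The commutator subgroup of the irreducible group $H$ contains an element of trace different from $2$. So we can choose such a $w$ with $T_w-2\notin\mathfrak m$. □

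Order the Frobenius eigenvalues $\alpha_v,\beta_v$ at each $v\in Q_N$, and take the summand where $U_v\equiv\alpha_v$. Form its derived tensor product over $\mathcal O[D]$ with $\bigotimes_{v\in\Sigma}\sigma_v$. This gives a perfect complex $C_N(\sigma)$ over $\mathcal O[\Delta_N]$. With $Q_0=\emptyset$, we have
$$C_N(\sigma)\otimes^{\mathbf L}_{\mathcal O[\Delta_N]}\mathcal O\simeq C_0(\sigma).\tag{3}$$

We recall why, in order to include $\ell=2$. Work modulo $\varpi$ at Iwahori level at $v\in Q_N$. Let $e_v$ be the projector to the chosen summand and $s$ the reflection in the Hecke algebra, so that $se_vs=1-e_v$. Restriction from maximal level is injective, since $\mathrm{tr}\circ(U_v-\beta_v)\circ\mathrm{res}\equiv\alpha_v-\beta_v$. Its image is fixed by $s$, so $e_v\circ\mathrm{res}$ is injective. It is surjective because $e_v\circ\mathrm{res}\circ\mathrm{tr}\circ e_v=e_v(1+s)e_v=e_v$.

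*Local–global compatibility.* The following statements hold modulo nilpotent ideals whose exponents are bounded independently of $N$.

1. The Hecke algebra of $C_N(\sigma)$ carries a deformation of $\bar\rho$ unramified outside $S\cup Q_N$. Its characteristic polynomials on inertia at $\Sigma$ and $Q_N$ are given by $\sigma$ and $\Delta_N$ [ACC+, Theorems 2.3.7 and 3.1.1].
2. Suppose that each $\sigma_v$ with $v\mid\ell$ is a lattice in the type attached to some $\tau_v$. Then the deformation at $v$ factors through $X_{\tau_v}$, or through the potentially semistable locus if $\sigma_v$ is a twist of the Steinberg representation. Each element of the Bernstein centre, multiplied by a fixed power of $\ell$, acts as the function on this locus given by the local Langlands correspondence. This is Hevesi's theorem [He, Theorem 1.4 and §5]. Its hypotheses follow from (b) and our reductions.

*Patching.* Let $S_\infty$ be $\mathcal O[[\mathbb Z_\ell^{2r}]]$ with $4|S|-1$ framing variables adjoined. By (3), the minimal free complexes representing $C_N(\sigma)$ have ranks independent of $N$. So, modulo any open ideal of $S_\infty$, there are only finitely many possibilities for these complexes and for maps between them. We pass to the limit along an ultrafilter, as in [ACC+, §6.4], for all our $\sigma$ at once.

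The result is a perfect $S_\infty$-complex $C(\sigma)$ for each $\sigma$, with $C(\sigma)\otimes^{\mathbf L}_{S_\infty}\mathcal O\simeq C_0(\sigma)$. A finite $S_\infty$-algebra acts on all of them, and its reduced spectrum is closed in $\operatorname{Spec}R_\infty$. Exact sequences of coefficients, isomorphisms modulo $\varpi$, and Hecke operators at $S$ pass to the limit. So do statements 1 and 2, because the exponents are bounded.

Thus $H^*(C(\sigma))$ is supported on a union of irreducible $\mathcal O$-flat subschemes $\mathbf X\subset\operatorname{Spec}R_\infty$. Each is given by choosing a local component $X_v$ for every $v\in S$, and has dimension
$$1+4|S|+2d+(2r-4d)=\dim S_\infty-(2d-1).$$
Let $m(\sigma;\mathbf X)$ be the alternating sum of the lengths of the $H^i(C(\sigma))$ at the generic point of $\mathbf X$.

*Proof of Theorem 1.2.* Write $\mathrm{Iw}$ for the coefficient system corresponding to Iwahori level and trivial character at all $v\in S$. Its local components are $X^u$, $X^s$ and, above $\ell$, also $X^n$.

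The cohomology of $C_0(\mathrm{Iw})[1/\ell]$ is nonzero because of $\pi_0$, and lies in $2d$ consecutive degrees [ACC+, Theorem 2.4.10]. Localize $C(\mathrm{Iw})$ at the augmentation prime of $S_\infty$. By [CG, Lemma 6.2], it has a single nonzero cohomology group, of codimension exactly $2d-1$. Hence $m(\mathrm{Iw};\mathbf X)\ne0$ for some $\mathbf X$. We show that this holds for all $\mathbf X$, by changing one place at a time.

Fix $v$. At each $w\neq v$ keep the coefficients $\mathrm{Iw}$ and fix a component $X_w$. Abbreviate the multiplicity to $m(\sigma_v;X_v)$. If $C(\sigma)$ and $C(\sigma')$ agree modulo $\varpi$, then
$$\sum_{X_v}m(\sigma_v;X_v)[\bar X_v]=\sum_{X_v}m(\sigma'_v;X_v)[\bar X_v].\tag{4}$$
Indeed, $\sum_{\mathbf X}m(\sigma;\mathbf X)[\bar{\mathbf X}]$ is the cycle of the derived reduction of $C(\sigma)$. The terms for different choices of the $X_w$ can be separated, since the cycles $[\bar X_w]$ are independent (Lemmas 3.1 and 3.2). The same reasoning applies to ordinary summands.

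(i) Let $v\in\Sigma$. Compare $\mathrm{Iw}$ with a character $\chi\otimes\chi^{-1}$, where $\chi$ has $\ell$-power order greater than $2$. By Lemma 3.1, the right side of (4) is a multiple of one cycle, in which both $\bar X^u$ and $\bar X^s$ occur. So $m(\mathrm{Iw};X^u)$ and $m(\mathrm{Iw};X^s)$ vanish together.

(ii) Let $v\mid\ell$. Compare the representations induced from the trivial character of $\mathrm{Iw}_{v,1}$ and from a nontrivial character of its quotient $k_v$, the residue field. They agree modulo $\varpi$. In characteristic zero, their difference is the sum of the one-dimensional and the irreducible principal series representations of $\mathbf{GL}_2(k_v)$, minus the sum of the cuspidal ones. So every tame potentially crystalline type occurs once, with a sign. By (4) and Lemmas 3.2 and 3.3,
$$m(1;X^u)=m(1;X^n),$$
where $1$ denotes the trivial representation of $\mathbf{GL}_2(\mathcal O_{F_v})$.

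(iii) Let $v\mid\ell$. Choose a character $\chi$ of $\mathcal O_{F_v}^\times/\mu$ of order $\ell$, with conductor $v^c$. Use the type induced from $\Gamma_0(v^c)$, with $\chi$ on the lower right entry. By Hida's independence of level, its $U_v$-ordinary summand agrees modulo $\varpi$ with the ordinary summand of $C(\mathrm{Iw})$.

By statement 2, $U_v$ is a Frobenius eigenvalue at each point of characteristic zero in the support. When it is a unit, weak admissibility gives an unramified line. So the top-dimensional supports of the two summands lie in $X(1,\epsilon^{-1}\chi^{\pm1})$ and $X(1,\epsilon^{-1})$. As in (i), $m(\mathrm{Iw}^{\rm ord};X^u)$ and $m(\mathrm{Iw}^{\rm ord};X^s)$ vanish together.

(iv) Let $v\mid\ell$. At the generic point of $\mathbf X$, each $H^i(C(\mathrm{Iw}))$ is a module of finite length for the Iwahori–Hecke algebra. Its central character is given by the Frobenius eigenvalues.

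For $X_v=X^u$ or $X^n$, the ratio of these eigenvalues is not $|k_v|^{\pm1}$. (On $X^n$ this ratio would force ordinarity.) So every simple constituent is a principal series module. It has dimension two and a spherical line, and for $X^u$ it has an ordinary line. For $X_v=X^s$ there are no spherical vectors, by statement 2. So every constituent is a Steinberg module, which is ordinary. Therefore
$$m(\mathrm{Iw};X^n)=2m(1;X^n),\qquad m(\mathrm{Iw};X^s)=m(\mathrm{Iw}^{\rm ord};X^s),$$
$$m(\mathrm{Iw};X^u)=2m(1;X^u)=2m(\mathrm{Iw}^{\rm ord};X^u).$$

By (i)–(iv), every $m(\mathrm{Iw};\mathbf X)$ is nonzero. The representation $\rho$ defines a point of some $\mathbf X$ lying over the augmentation of $S_\infty$. This point is in the support of $H^*(C(\mathrm{Iw}))$, and hence, by Nakayama's lemma, in that of $H^*(C_0(\mathrm{Iw}))[1/\ell]$. So $\rho$ is modular, by [ACC+, Theorem 2.4.10]. □

## 5. Congruences

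Fix a CM field $F$ and $x\in F-\{0,1\}$. Call $x$ *good* if every $V_{a,b}[x]$ is modular over its field of definition $F(\zeta_N)$.

PROPOSITION 5.1. *If some $V_{a,b}[x]$ is modular and does not have CM, then $x$ is good.*

Following [Da], we change $(a,b)$ one prime at a time. To keep the reductions tractable, we first add to $(a,b)$ a pair of order $p^k$. This creates a good dihedral prime in the sense of Khare and Wintenberger. The device is due in this setting to [MPV], whose Theorem 4.3 is essentially the case $i=\pm j$, $x\in\mathbb Q$ of Lemma 5.4 below.

LEMMA 5.2. *If $\bar\rho(G_{\tilde F})$ contains $\mathbf{SL}_2(\mathbb F_q)$ with $q\ne2,3,5$, then $\bar\rho$ is tractable over every cyclotomic extension of $F$ containing $\zeta_{2\ell}$.*

*Proof.* On the commutator subgroup of $G_{\tilde F}$, all conjugates of $\bar\rho$ have the same simple projective image. By Goursat's lemma, those with distinct kernels are independent. So some element of this subgroup has nontrivial semisimple image under all of them. □

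For nonzero integers $i,j$, put $h(z)=z^i\big((z-1)/(z-x)\big)^j$. The zeros $z_\pm$ of $h'/h$ are the roots of $i(z-1)(z-x)+j(1-x)z$. This polynomial has discriminant
$$\Delta=(1-x)\big((i-j)^2-x(i+j)^2\big).$$
Put $\gamma=h(z_+)/h(z_-)$. Call $(p,i,j)$ *auxiliary* if:

* the prime $p>\max(5,2[\tilde F:\mathbb Q])$ is unramified in $F$;
* $x,1-x,i,j,\Delta$ are units at all places above $p$;
* $\gamma$ is not a root of unity.

LEMMA 5.3. *Let $p$ be large, and let $v\mid p$ be a place of $\mathbb Q(x)$ of degree at most two. There is an auxiliary $(p,i,j)$ with $p\nmid i\pm j$ and with $\Delta$ a nonsquare at $v$.*

*Proof.* Put $r=(i-j)/(i+j)$. Since $x$ generates the residue field at $v$, the norm to $\mathbb F_p$ of $(1-x)(r^2-x)$ is a squarefree polynomial in $r$ of degree $2$ or $4$. By Weil's bound it takes nonsquare values for about half of the $r$. So some class of $(i,j)$ modulo $p$ satisfies all the conditions at $p$.

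Fix a complex embedding and let $(i,j)$ vary in $\mathbb R^2$. Then $\log|\gamma|$ is homogeneous of degree one. Its derivative in $i$ is $\log|z_+/z_-|$, because the $z_\pm$ are critical points. This derivative is nonzero when $|j/i|$ is large. So $|\gamma|\neq1$ on an open cone, and this cone meets every class modulo $p$. □

LEMMA 5.4. *Let $(p,i,j)$ be auxiliary, let $k$ be large, and let $\ell\ne p$. Let $a,b\in\frac1N\mathbb Z/\mathbb Z$ with $p\nmid N$, and put*
$$\rho=V_{a+i/p^k,\;b+j/p^k}[x].$$
*Each decomposition group above $p$ of $\mathbb Q(x,\zeta_{Np^k})$ permutes two complementary lines of $\rho$ as it permutes $z_\pm$. Wild inertia acts on them by characters whose ratio is the Kummer character $\kappa$ of $\gamma^{1/p^k}$. Moreover $\kappa\neq1$.*

*Proof.* Realize $\rho$ in the cohomology of the fibre product of a $\mu_N$-cover with $y^{p^k}=h(z)$. Consider the discs $z=z_\pm+\delta s$, $|s|\le1$, where $\delta^2=p^k(\zeta_p-1)$. Over them the $\mu_N$-cover is trivial. Expanding $\log h$ gives
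$$\big(h(z)/h(z_\pm)\big)^{1/p^{k-1}}=1+(\zeta_p-1)^p\big(c_\pm s^2+\cdots\big),$$
where $c_\pm$ is a unit and the omitted terms have positive valuation. So the inverse image of each disc is a union of affinoids with reduction $w^p-w=\bar c_\pm s^2$. The covering group permutes them transitively, with stabilizer $\mu_p$.

These curves have positive genus, so they occur in the stable reduction. The sum of their $H^1$ is an equivariant subquotient of the $H^1$ of the cover. Each disc contributes one line to our eigenspace, and the two lines exhaust $\rho$.

Wild inertia fixes $z_\pm$, $\delta$ and the $N$-th roots of units. So it acts over each disc by the covering transformation through which it moves $h(z_\pm)^{1/p^k}$. This gives the ratio $\kappa$.

Finally, $\gamma$ is a unit of $\mathbb Q_p^{\rm ur}$ with $\log\gamma\neq0$. For large $k$ it is not a $p^k$-th power there. Since $p$ is odd, it is not one in $\mathbb Q_p^{\rm ur}(\zeta_{p^k})$ either. □

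We record a consequence. Let $N\le2$, so that $\rho$ extends projectively to $F'=\mathbb Q(x)\mathbb Q(\zeta_{p^k})^+$ by Lemma 2.2. Suppose that the projective image of $G_{F'}$ under $\rho$ or $\bar\rho$ normalizes a torus, and acts on it by a sign character $\eta$. Let $\omega$ and $\nu$ be the signs by which $G_{F'}$ acts on $\zeta_{p^k}$ and on $z_\pm$. An element $\sigma$ of a decomposition group conjugates $\kappa$ into $\kappa^{\omega\nu(\sigma)}$, and also into $\kappa^{\eta(\sigma)}$. Hence
$$\eta=\omega\nu\quad\text{on every decomposition group above }p.\tag{5}$$

LEMMA 5.5. *Suppose that $(a,b)$ and $(a',b')$ have the same $2$-primary parts, and that neither $V_{a,b}[x]$ nor $V_{a',b'}[x]$ has CM. If one of these is modular, so is the other.*

*Proof.* Let $N$ be a common denominator, and assume $\zeta_N\in F$. By [ACC+, Lemma 7.1.3], for a set of primes $p$ of density one, both mod $p$ images of $G_{\tilde F}$ contain $\mathbf{SL}_2(\mathbb F_p)$. Take such a $p$, large and totally split in $F$, and choose $(i,j)$ by Lemma 5.3. By Lemma 5.2 and Theorem 1.2 at $p$, we may add $(i,j)/p^k$ to both pairs.

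Now change the $\ell$-primary parts one at a time, for the odd primes $\ell\mid N$. It suffices to show that each reduction $\bar\rho$ which occurs is tractable over $F(\zeta_{p^k})$. By Lemma 5.4, $\bar\rho$ is irreducible at a place where $\Delta$ is a nonsquare. Its projective image has an element of order $p\ge7$. So Dickson's classification gives (a).

For (b), fix a wild inertia group above $p$ of $\tilde F(\zeta_{p^k})$. The conjugates of $\gamma$ give fewer than $p$ Kummer characters of this pro-$p$ group, all nontrivial. Their kernels have index at least $p$, so they do not cover the group. Any $g$ outside them satisfies (b). □

For $\ell=2$ we must also exclude dihedral images. We do so by reciprocity.

LEMMA 5.6. *There is a pair $(a_0,b_0)$, both of odd order $p^k$, such that the mod $2$ image of $G_{\tilde F(\zeta_{p^k})}$ under $V_{a_0,b_0}[x]$ contains $\mathbf{SL}_2(\mathbb F_q)$ with $q\ge4$.*

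*Proof.* Put $F_0=\mathbb Q(x)$. Let $S_0$ consist of the places of $F_0$ which divide $2\infty$, or at which $x$ or $1-x$ is not a unit. Let $\Omega/\mathbb Q$ be a finite Galois extension containing $F_0$, $\sqrt{-1}$ and all quadratic extensions of $F_0$ unramified outside $S_0$.

Choose a place of $\Omega$, above a large prime $p$, whose Frobenius is a complex conjugation. Then $p\equiv3\pmod4$. Since $F_0$ is totally real or CM, the induced place $v$ of $F_0$ has degree at most two. Moreover $v$ splits in every quadratic extension of $F_0$ which is unramified outside $S_0$ and split at the real places.

Choose $(i,j)$ by Lemma 5.3, and put $(a_0,b_0)=(i,j)/p^k$. By Lemma 5.4, the mod $2$ representation of $G_{F_0(\zeta_{p^k})}$ is irreducible, and its projective image has order divisible by $p$. If this image is not dihedral, it is a simple group $\mathbf{SL}_2(\mathbb F_q)$. It then does not shrink over $\tilde F(\zeta_{p^k})$, because $p>[\tilde F:\mathbb Q]$.

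Suppose that it is dihedral, and let $\eta$ be the resulting character of $G_{F'}$. By (5) and good reduction, $\eta\omega$ is unramified outside $S_0$. It takes the value $-1$ at the place above $v$.

It is also trivial at every real place. Indeed, at such a place complex conjugation inverts the loops around the endpoints of the real interval containing $x$. One endpoint is $0$ or $\infty$, where the projective monodromy has order $p^k$. So complex conjugation has nontrivial projective image. A torus in characteristic $2$ has no involution, so $\eta=-1=\omega$ there.

Restrict $\eta\omega$ to the ideles of $F_0$. We get a character of order at most two, unramified outside $S_0$ and trivial at the real places. Since $F'/F_0$ has odd degree and is totally ramified at $v$, its value at $v$ is $-1$. This contradicts the choice of $v$. □

*Proof of Proposition 5.1.* Let $V_{a',b'}[x]$ be another fibre. We may assume that it does not have CM. In both $(a,b)$ and $(a',b')$, replace the odd part by $(a_0,b_0)$. The two new fibres are congruent modulo $2$. By Lemmas 5.6 and 5.2, their reduction is tractable and they do not have CM. Theorem 1.2 at $2$ links them to each other, and Lemma 5.5 links them to the original fibres. □

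## 6. Proof of the main result

By Lemma 2.1, after permuting $0,1,\infty$, Theorem 1.1 follows from the next statement.

THEOREM 6.1. *Let $F$ be a CM field containing $\zeta_{60}$. Then every $x\in F-\{0,1\}$ is good.*

Write $x\sim y$ if $x$ and $y$ are both good or both not good. Recall that $\phi(t)=(2t-1)^2$, and put $\psi(t)=1-\phi(t)=4t(1-t)$. Fix an embedding $F\subset\mathbb C$.

LEMMA 6.2. *We have $x\sim1/x$. If $E_x$ does not have CM, then $x\sim1-x$ and $x\sim\phi(x)$. If $x\notin[0,1]$, then $x\sim\phi(x)$ in any case.*

*Proof.* The first assertion follows from Lemma 2.1. The curves $E_x$ and $E_{1-x}$ are twists, so Proposition 5.1 gives $x\sim1-x$ when they do not have CM. By Lemma 2.1 and Proposition 5.1, $x\sim\phi(x)$ as soon as some $V_{c,c}[x]$ does not have CM.

It remains to find such a $c$ when $E_x$ has CM and $x\notin[0,1]$. Write $4x=w+2+w^{-1}$, so that $|w|\ne1$. For $i=j=1$ one finds $\gamma=w^{\pm2}$, so $(p,1,1)$ is auxiliary for large $p$. Take $c=\frac12+p^{-k}$, and extend $\rho=V_{c,c}[x]$ to a compatible system over $F'$ by Lemma 2.2.

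If $\rho$ had CM, then (5) would give $\rho\simeq\rho\otimes\eta$, with $\eta$ quadratic and ramified above $p$. The reduction of $\rho$ modulo $p$ is a twist of $E_x[p]$. After adjoining the CM field of $E_x$, this is a sum of two characters, whose ratio would have to be $\eta$. By the theory of complex multiplication, this fails for large $p$. □

We need two particular families:
$$I=V_{4/15,\,1/15},\qquad W=V_{(31,19,11,59)/60}.$$

Modulo $2$, the projective monodromies of $I$ have orders $5,2,3$. They define an $A_5$-cover of genus zero. The group $A_5=\mathbf{SL}_2(\mathbb F_4)$ is its own normalizer in $\mathbf{PGL}_2(\bar{\mathbb F}_2)$, so it is also the arithmetic monodromy group. Call $y$ *icosahedral* if the projective image of $G_{\tilde F}$ under $\bar I[y]$ is all of $A_5$. In that case $\bar I[y]$ is tractable, and by Proposition 5.1, $y$ is good if and only if $I[y]$ is modular.

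The family $W$ has no unipotent monodromy, but its fibres have weight two. Indeed, the unit multiples of its numerators modulo $60$ are $\{1,29,41,49\}$, $\{7,23,43,47\}$ and their negatives, and each set has sum $120$. Its parameters are those of $I$ shifted by $1/4$, so $W\equiv I$ modulo $2$.

Let $J$ be the pullback of $W$ by $\psi$. Call $y$ *general* if $\psi(y)$ is icosahedral and neither $E_y$ nor $E_{\psi(y)}$ has CM. For general $y$ we have $y\sim\phi(y)\sim\psi(y)$. So Theorem 1.2 at $2$ gives
$$y\text{ is good}\iff J[y]\text{ is modular}.\tag{6}$$

Modulo $5$, the projective monodromies of $W$ have orders $2,2,6$. Those of the reduction $\bar J$ of $J$ modulo $5$ therefore have orders $2,2,3$ at $0,1,\infty$. They define an $S_3$-cover of genus zero. The arithmetic monodromy group normalizes $S_3$, so it lies in a dihedral group of order $12$. It acts on $A_3$ by the quadratic character of $\sqrt{\beta t(t-1)}$, for some $\beta\in F^\times$.

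We use Hilbert's irreducibility theorem on the Weil restriction of $\mathbb P^1_F$, as is done in [OA]. Take finitely many local systems with finite monodromy on an open subset of $\mathbb P^1_F$, and a number field $L\supset\tilde F$. Then there are infinitely many $F$-points at which, for each system, the joint image of $G_L$ under the $[F:\mathbb Q]$ conjugate fibres contains the product of the geometric monodromy groups. Recall also that $E_y$ has CM for only finitely many $y\in F$.

*Proof of Theorem 6.1.*

*Step 1: we may assume that $x$ is icosahedral.* By Lemma 6.2 we may assume that $x\notin[0,1]$. Since $\phi$ replaces $w$ by $w^2$, the points $\phi^m(x)$ are distinct, lie outside $[0,1]$, and are all equivalent to $x$.

Take the quotient of the $A_5$-cover by a proper subgroup, and pull it back by $\phi^{m_0}$. The result is geometrically connected, since $\phi^{m_0}$ has solvable monodromy. It is branched at the $2^{m_0-1}$ points above $0$, so it has genus at least two for large $m_0$. By Faltings's theorem it has finitely many $\tilde F$-points. Hence $\phi^m(x)$ is icosahedral for large $m$.

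*Step 2: a congruence modulo $2$.* Let $Z_1$ be the twist of the $A_5$-cover by the projectivization of $\bar I[x]$. It has a rational point above $x$, so $Z_1\simeq\mathbb P^1_F$. If $x_1\neq0,1,\infty$ is the image of a point of $Z_1(F)$, then $\bar I[x_1]$ is a twist of $\bar I[x]$. So $x_1\sim x$ by Theorem 1.2.

The covers defined by $\psi^*\bar I$ and $\bar J$ remain geometrically connected over $Z_1$. For the first, this is because it is an $A_5$-cover with different ramification, namely $5,5,3$. For the second, it is because $S_3$ is solvable.

By Hilbert's theorem we can take $x_1$ general. We can also arrange that the joint image of the conjugates of $\bar J[x_1]$ contains $S_3^{[F:\mathbb Q]}$, over a field $L$ containing the quadratic subextension of $F(\zeta_{2^\infty})/F$. Over each $F(\zeta_{2^m})$, the sign character then stays nontrivial, and commutators supply $A_3^{[F:\mathbb Q]}$. So $\bar J[x_1]$ is tractable over all these fields.

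*Step 3: a congruence modulo $5$.* Consider the cover classifying isomorphisms between the projectivizations of $\bar J$ and $\bar J[x_1]$. Let $Z_2$ be its component through the identity above $x_1$. Geometrically it is the $S_3$-cover. On it, $t$ has three double zeros and two triple poles.

Choose an odd prime $p$ unramified in $F$, and let $Z_3\to Z_2$ be the double cover
$$p\,u^2=\beta t.$$
It has two branch points, so it has genus zero. Replacing $F$ by some $F(\zeta_{2^m})$ kills its Brauer class, and we may assume that $Z_3\simeq\mathbb P^1_F$. We still have $\sqrt p\notin F$.

Let $x_2$ be the image of a point of $Z_3(F)$, and put $x_3=1/(1-x_2)$. The cover $Z_3\to\mathbb P^1$ is solvable, so by Hilbert's theorem we can take both $x_2$ and $x_3$ general. The representation $\bar J[x_2]$ is a twist of $\bar J[x_1]$. So Theorem 1.2 at $5$, together with (6) and Lemma 6.2, gives
$$x\sim x_1\sim x_2\sim x_3.$$

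The pullback of $\bar J$ by $1/(1-t)$ has monodromy of order $3$ at $t=1$, where $Z_3$ has ramification index $2$. So we may also require that the joint image of the conjugates of $\bar J[x_3]$ contain $A_3^{[F:\mathbb Q]}$.

*Step 4: the point $x_3$ is good.* We have
$$\beta x_3(x_3-1)=\frac{\beta x_2}{(1-x_2)^2}\in p\,F^{\times2}.$$
So $\bar J[x_3]$ is tractable, and is induced from a character $\bar\chi$ of the CM field $M=F(\sqrt p)$.

For each conjugate pair $\tau,\bar\tau$ of embeddings of $F$, extend $\tau$ by $\sqrt p\mapsto\sqrt p$ and $\bar\tau$ by $\sqrt p\mapsto-\sqrt p$. This gives a CM type of $M$ containing exactly one extension of each embedding of $F$. Take an algebraic Hecke character of this infinity type. After a twist of finite order, its $5$-adic realization lifts $\bar\chi$.

Its induction to $G_F$ has weight two, is modular, and lifts $\bar J[x_3]$. By Theorem 1.2, $J[x_3]$ is modular. By (6), $x_3$ is good, and hence so is $x$. □

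*Remark.* Theorem 1.1 keeps two hypotheses, and I have not been able to remove either. Without a unipotent $\sigma_j$, the Hodge–Tate weights are usually irregular, and the fibres include even icosahedral Artin representations. Without the condition on $F$, the statement would include the modularity of elliptic curves over all number fields.
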